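\documentclass[leqno,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\PP}{\mathcal P}
\newcommand{\LL}{\mathcal L}
\newcommand{\gc}{g_{n,\gamma}}
\newcommand{\kg}{\kappa_\gamma}
\newcommand{\EG}{\boldsymbol\Gamma}
\newcommand{\e}{\epsilon}

\title{\bf Positive mass and sharp asymptotics for the Green's functions of the fractional conformal Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the positive mass conjecture of Kim--Musso--Wei for the fractional conformal Laplacian, with its rigidity statement, for all $\gamma\in(0,1)$ and $n\ge2$. It follows from a sharp pointwise lower bound for the Green's function of a Poincar\'e--Einstein manifold in terms of the renormalized distance on its conformal infinity. This bound needs no local flatness. It also holds for $\gamma\in(1,2)$ when the operator and the Yamabe constant are positive. Finally, we compute the singular terms in the expansion of Mayer--Ndiaye and extend that expansion to $\gamma=\frac12$.
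\end{abstract}

\tableofcontents

\section{Introduction and statement of the results}

In Yamabe type problems the global geometry enters through one number, the constant term in the expansion of a Green's function. For the conformal Laplacian its sign is given by the positive mass theorem. This paper determines the sign for the fractional conformal Laplacian.

We begin with the setting. Let $X$ be the interior of a compact connected manifold $\overline X$ of dimension $n+1$, $n\ge2$, with boundary $M$. Let $g^+$ be an asymptotically hyperbolic metric on $X$ with conformal infinity $(M,[h])$. The choice of $h$ fixes a geodesic defining function $y$, for which
\[
g:=y^2g^+=dy^2+h_y\quad\text{near }M,\qquad h_0=h.
\]
As in \cite{MN,KMW}, we take $g$ to be smooth on $\overline X$. The conformal infinity is \emph{minimal} if $M$ has zero mean curvature for $g$. The manifold is \emph{Poincar\'e--Einstein} (PE) if $Ric_{g^+}=-ng^+$, and its conformal infinity is then minimal.

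For $0<\gamma<\frac n2$ put
\[
s=\tfrac n2+\gamma,\qquad \mu=\tfrac n2-\gamma,\qquad \square=-\Delta_{g^+}-s\mu .
\]
Suppose $\lambda_1(-\Delta_{g^+})>s\mu$. Given $\varphi\in C^\infty(M)$, let $u=\PP\varphi$ solve $\square u=0$ with $y^{-\mu}u\to\varphi$ on $M$. The fractional conformal Laplacian $P^\gamma_h\varphi$ is the normalized coefficient of $y^s$ in $u$, see \cite{GZ,CG}. The operator $P^1_h$ is the conformal Laplacian. When $P_h^\gamma$ is positive definite, we write $P^\gamma_h>0$ and denote its Green's function by $G=G^\gamma_h$. For $\gamma<1$ and $a\in M$,
\[
\Gamma_a=y^{-\mu}\,\PP\big(G(\cdot,a)\big)
\]
is the Green's function of the extension problem with weighted Neumann condition, see \cite[Proposition 1.5]{KMW} and \cite[Section 4]{MN}. On the hyperbolic half space $\Gamma_0(z)=\gc|z|^{-2\mu}$, where $z=(y,x)$ and $\gc$ is given in \eqref{const}.

Kim--Musso--Wei \cite[Conjecture 1.6]{KMW} considered PE-manifolds with $\gamma\in(0,1)$ and $P_h^\gamma>0$, whose conformal infinity is locally conformally flat or two-dimensional. They conjectured that
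\[
\Gamma_a=\gc|z|^{-2\mu}+A+o(1),\qquad A\ge0,
\]
with $A=0$ only for the hyperbolic space. Mayer--Ndiaye \cite{MN} proved the expansion for $\gamma\ne\frac12$ and left the sign of $A$ open. For $\gamma=\frac12$ the sign is governed by the classical positive mass theorem, see \cite{Es}. Recently Almaraz--de Lima--Wang \cite{ALW} identified $A$ with an ADM type mass, whose positivity they also leave as a conjecture. Positivity of $A$ is a hypothesis in \cite[Theorem 1.7]{KMW} and in the study of the fractional Yamabe flow \cite{CSS}. The fractional Yamabe problem itself has been approached without it, by the barycenter method \cite{MN2} and by the volume comparison of Wang--Zhou \cite{WZ}. For $\gamma\in(1,2)$, Case--Chang \cite[Corollary 7.10]{CC} proved $G>0$ if some representative has nonnegative scalar curvature and semi-positive fractional $Q$-curvature.

We work under one of the following two conformally invariant hypotheses.
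\begin{itemize}
\item[(H1)] $\gamma\in(0,1)$, the conformal infinity is minimal, $Ric_{g^+}\ge-ng^+$, $\lambda_1(-\Delta_{g^+})>s\mu$ and $P^\gamma_h>0$.
\item[(H2)] $\gamma\in(1,2)$, $n>2\gamma$, $(X,g^+)$ is PE, $P^1_h>0$ and $P^\gamma_h>0$.
\end{itemize}
For PE-manifolds, (H1) consists of the standing assumptions of the conjecture, without local flatness. It holds for all $\gamma\in(0,1)$ if $n\geq3$ and $P^1_h>0$, by \cite{Lee,GuQ}. Under (H2) one has $\lambda_1(-\Delta_{g^+})=\frac{n^2}4$ by \cite{Lee}.

The \emph{renormalized distance} between distinct points $x,\xi\in M$ is defined by
\begin{equation}\label{rho}
\varrho(x,\xi)^2=\lim_{y,y'\to0}y\,y'\exp d_{g^+}\big((y,x),(y',\xi)\big),
\end{equation}
cf.\ \cite{GGSU}. For the hyperbolic half space it equals $|x-\xi|$. We define the \emph{mass} at $a\in M$ as
\begin{equation}\label{mass}
A(a)=\liminf_{x\to a}\big(G(x,a)-\gc\,\varrho(x,a)^{-2\mu}\big).
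\end{equation}
Our first result makes no assumption on the local geometry of $M$.

\begin{thm}\label{T1}
Assume (H1) or (H2). If $(X,g^+)$ is the hyperbolic space $\HH^{n+1}$, then $G=\gc\,\varrho^{-2\mu}$. Otherwise for every $a\in M$ there is $c_a>0$ such that
\[
G(x,a)\ \ge\ \frac{\gc}{\varrho(x,a)^{n-2\gamma}}+c_a\qquad\text{for all }x\in M\setminus\{a\}.
\]
In particular $A(a)\in[0,\infty]$, and $A(a)=0$ at some point if and only if $(X,g^+)=\HH^{n+1}$. Under (H1),
\begin{equation}\label{formula}
A(a)=\mu\,\kg\,\gc\int_Xy^\mu\,\Gamma_a\,e^{-\mu b}\,d\nu ,
\end{equation}
where $b$ is the Busemann function \eqref{bus} of $a$, $\nu=n-\Delta_{g^+}b$ is a nonnegative measure, and $\kg>0$ is given in \eqref{const}.
\end{thm}

The next result shows that $A(a)$ is the constant term of the Green's function under the expected decay condition. Here and below $H_j$ denotes a function which is homogeneous of degree $j$ and smooth away from the origin.

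\begin{thm}\label{T2}
Let $(X,g^+)$ be PE and assume (H1) or (H2). Suppose that $h_{ij}=\delta_{ij}+O(|x|^m)$ in some coordinates centered at $a$, where $m$ is an integer with $2m>n-2\gamma$. Then for some $\alpha>0$
\[
G(x,a)=\frac{\gc}{|x|^{n-2\gamma}}+\sum_{m\le j\le n-2\gamma}H_{j-n+2\gamma}(x)+A(a)+O(|x|^\alpha).
\]
The terms $H_{j-n+2\gamma}$ are given by \eqref{Hj} and depend only on the Taylor expansion of $h$ at $a$. The constant $A(a)$ is finite and nonnegative, and it vanishes if and only if $(X,g^+)=\HH^{n+1}$.
\end{thm}

With $m=2$ the theorem applies at every point of every such manifold with $n<4+2\gamma$. It also applies in every dimension when $h$ is flat near $a$, and then the sum is empty. In that case $h_y=\delta+y^nh^{(n)}(x)+O(y^{n+1})$ near $a$, and we obtain the conjecture.

\begin{thm}\label{T3}
Let $(X,g^+)$ be PE and assume (H1), the value $\gamma=\frac12$ included. Suppose that $n=2$ or that $(M,[h])$ is locally conformally flat, and choose $h$ Euclidean near $a$. Then in Fermi coordinates at $a$
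\[
\Gamma_a(z)=\frac{\gc}{|z|^{n-2\gamma}}+H_{2\gamma}(z)+H_{1+2\gamma}(z)+w(z),\qquad w\in C^{2,\alpha},\quad w(0)=A(a)\ge0,
\]
and $A(a)=0$ if and only if $(X,g^+)=\HH^{n+1}$. Both homogeneous terms are given by \eqref{Hj}. In particular
\begin{equation}\label{H2g}
H_{2\gamma}(z)=-(n-2\gamma)\,\gc\,|z|^{n+2\gamma}\,h^{(n)}_{ij}(0)\,x^ix^j\int_y^\infty\frac{\tau^{n+1}\,d\tau}{(\tau^2+|x|^2)^{n+2}}.
\end{equation}
\end{thm}

The formulation in \cite{KMW} also asks for a H\"older continuous tangential gradient of the remainder. By \eqref{H2g} this additional claim is false in general, see Remark \ref{R1}. The Ricci bound cannot be dropped, see Remark \ref{R2}. We do not treat $\gamma>2$, where our method breaks down. For $\gamma=3$ the strong maximum principle is known to fail on some closed manifolds \cite{GLW}.

We now describe the proofs and their sources. For $\gamma<1$, the Laplacian comparison theorem makes $e^{-\mu b}$ a subsolution of $\square$. We show that its weighted Neumann datum is exactly a Dirac mass at $a$, although $b$ is only Lipschitz. Comparison arguments of this kind go back to Cheeger--Yau \cite{CY}. They were applied to the fractional Yamabe constant in \cite{WZ}, and to the mass of closed Einstein four-manifolds in \cite{GM}. For $\gamma>1$ we compare $G$ with a power of the Green's function of $P^1_h$, as Hang--Yang \cite{HY} did for the Paneitz operator. Their pointwise identity is replaced by an integral identity for Lee's eigenfunction \cite{Lee}. That function was used to obtain signs of fractional $Q$-curvatures in \cite{GuQ,Wa,Zh}. The spectral radius argument which concludes this case is due, for the Paneitz operator, to \cite{HY} and to Li and Hang \cite{Li,Ha}.

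Section \ref{S2} collects the facts we need from scattering theory. Section \ref{S3} studies the Busemann function. Theorem \ref{T1} is proved in Section \ref{S4}, and Theorems \ref{T2} and \ref{T3} in Section \ref{S5}.

\section{Notations and preliminaries}\label{S2}

In this section we fix notations and derive a Green's formula. We write $P=P^\gamma_h$. Unless indicated otherwise, gradients, Laplacians and integrals on $X$ refer to $g^+$, and those on $M$ refer to $h$. With $\EG$ denoting Euler's function, let
\begin{equation}\label{const}
\gc=\frac{\EG(\mu)}{4^\gamma\pi^{n/2}\,\EG(\gamma)},\qquad \kg=\frac{2^{2\gamma-1}\EG(\gamma)}{\EG(1-\gamma)} .
\end{equation}
Then $\kg>0$ for $\gamma\in(0,1)$ and $\kg<0$ for $\gamma\in(1,2)$. We set $\ell=2$ if $\gamma<1$, and $\ell=\min\{n,4\}$ if $\gamma>1$. Thus $2\gamma<\ell\le4$.

Put $\LL U=y^{-\mu}\square(y^\mu U)$ and $\lambda=\partial_y\log\sqrt{\det h_y}$. Minimality means $\lambda=O(y)$. Near $M$,
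\[
\LL=-y\partial_y(y\partial_y-2\gamma)-y\lambda\,(y\partial_y+\mu)-y^2\Delta_{h_y}.
\]
For a PE-manifold, $h_y$ is even in $y$ modulo $O(y^n)$, and $\partial_y\lambda|_M=-\frac{R_h}{2(n-1)}$, see \cite{FG}. Let
\[
\Lambda=\frac{1}{4(\gamma-1)}\big(\Delta_h+\mu\,\partial_y\lambda|_M\big).
\]
For $U$ smooth up to $M$ we then have
\begin{equation}\label{ind}
U=U_0+y^2U_2+O(y^\ell)\ \Longrightarrow\ \LL U=4(\gamma-1)\,y^2(U_2-\Lambda U_0)+O(y^\ell).
\end{equation}

We use the following results of \cite{MM,JS,GZ}. They need only the spectral condition and the structure of $h_y$ just described. That structure also removes the possible poles at $\gamma=\frac12$ and $\gamma=\frac32$.

\begin{itemize}
\item[(S1)] For $\varphi\in C^\infty(M)$,
\[
y^{-\mu}\PP\varphi=\varphi+y^2\Lambda\varphi-\frac{P\varphi}{2\gamma\kg}\,y^{2\gamma}+o(y^{2\gamma})
\]
uniformly on $M$, and the expansion may be differentiated by $y\partial_y$.
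\item[(S2)] $P$ is a self-adjoint classical pseudo-differential operator with principal symbol $|\zeta|^{2\gamma}$. If $\hat h=\phi^{2/\mu}h$, then $P^\gamma_{\hat h}\varphi=\phi^{-s/\mu}P^\gamma_h(\phi\varphi)$. On a PE-manifold with $n\ge3$ and $\lambda_1(-\Delta_{g^+})=\frac{n^2}4$, one has $P^\gamma_h\varphi\to P^1_h\varphi$ uniformly as $\gamma\to1$.
\item[(S3)] $\PP$ has an integral kernel with $|\PP(z,\xi)|\le Cy^sd_g(z,\xi)^{-2s}$.
\end{itemize}

If $\varphi>0$, the negative part of $\PP\varphi$ has compact support, so it vanishes because $\lambda_1>s\mu$. Hence $\PP(z,\xi)\ge0$. By the strong maximum principle, $\PP\varphi>0$ whenever $0\le\varphi\not\equiv0$.

We also use the standard description of pseudo-differential kernels, see \cite[Chapter 7]{Ta} and \cite[Section 18.2]{Ho}. For $0<\beta<n$, the operators of order $-\beta$ are those whose kernel $k$ is smooth off the diagonal and satisfies in local coordinates
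\[
|\partial_\xi^{I}\partial_w^{J}k(\xi+w,\xi)|\le C_{I,J}|w|^{\beta-n-|J|}.
\]
We say that such a kernel has order $-\beta$. We use the same words for a function with one singular point that satisfies the estimates in $w$. Fix $0<\theta<\min\{1,2\mu\}$. By (S2), $G-\gc\,d_h^{-2\mu}$ has order $-2\gamma-\theta$ near the diagonal. Moreover:
\begin{itemize}
\item[(S4)] If $T-G$ has order $-2\gamma-\theta$, then $PT-\delta$ has order $-\theta$, and in particular it is integrable. This holds for kernels, and for functions with a singularity at one point.
\end{itemize}

\begin{lem}\label{Green}
Let $\varphi\in C^\infty(M)$ and $U\in C^\infty(X)$. Suppose that near $M$ we have $|U|+|y\partial_yU|\le\Theta(x)$ with $\Theta\in L^1(M)$, and that $U\to U_0$ and $y\partial_yU\to0$ for almost every $x$ as $y\to0$. Suppose also that over a neighborhood of $\operatorname{supp}\varphi$ the function $U_0$ is smooth and $U=U_0+y^2\Lambda U_0+O(y^\ell)$, an expansion that may be differentiated by $y\partial_y$. Then
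\[
\int_MU_0\,P\varphi=\kg\lim_{\e\to0}\int_{\{y>\e\}}\PP\varphi\;\square(y^\mu U).
\]
\end{lem}

\begin{proof}
Let $\Phi=y^{-\mu}\PP\varphi$. By Green's formula, the integral over $\{y>\e\}$ equals
\[
\int_{\{y=\e\}}y^{1-2\gamma}(\Phi\,\partial_yU-U\partial_y\Phi)\,dV_{h_y}.
\]
Insert (S1). The part $\varphi+y^2\Lambda\varphi$ of $\Phi$ contributes
\[
2\e^{2-2\gamma}\int_M(\varphi\Lambda U_0-U_0\Lambda\varphi)+O(\e^{\ell-2\gamma}),
\]
and the integral vanishes since $\Lambda$ is a symmetric differential operator. By dominated convergence, the rest of $\Phi$ contributes $\kg^{-1}\int_MU_0P\varphi$ in the limit.
\end{proof}

\section{The Busemann function of a boundary point}\label{S3}

In this section we study the Busemann function of a fixed point $a\in M$, first near $M$ and then near $a$. We end with a rigidity lemma.

Let $\{y\le y_0\}$ be a small collar of $M$. The function $\log\min\{y,y_0\}$ is $1$-Lipschitz for $g^+$, so the vertical lines in the collar are minimizing. Hence the limit
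\begin{equation}\label{bus}
b=\lim_{\e\to0}b_\e,\qquad b_\e=d_{g^+}\big(\cdot,(\e,a)\big)+\log\e
\end{equation}
is monotone and locally uniform, and $|db|=1$ almost everywhere. By the triangle inequality, the expression in \eqref{rho} decreases as $y$ or $y'$ decreases. Therefore $\varrho$ is well defined and bounded above, and
\[
\varrho(x,a)^2=\lim_{y\to0}y\,e^{b(y,x)}.
\]
If $h$ is replaced by $\omega^2h$, then $\varrho(x,\xi)^2$ is multiplied by $\omega(x)\omega(\xi)$.

\subsection{Behavior near the conformal infinity}

\begin{lem}\label{geo}
Let $y_0$ be small and let $\sigma$ be a geodesic segment of $g^+$ in the collar. Let $y_\sigma=\max_\sigma y$, and let $\vartheta\in[0,\pi]$ be the angle between $\dot\sigma$ and $\partial_y$. Then $\vartheta$ is nondecreasing, $\sin\vartheta\le2y/y_\sigma$, and the $g$-length of $\sigma$ is at most $4\pi y_\sigma$.
\end{lem}

\begin{proof}
This is clear for vertical segments. Otherwise $0<\vartheta<\pi$ along $\sigma$. Since $\nabla^2(-\log y)=y^{-2}(h_y-\frac y2\partial_yh_y)$, in arclength we have
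\[
\dot y=y\cos\vartheta,\qquad\dot\vartheta=(1+O(y))\sin\vartheta .
\]
So $\vartheta$ increases and $y$ has at most one critical point, a maximum. Also $|\frac d{dt}\log\frac{\sin\vartheta}y|\le C|\dot y|$. Thus for small $y_0$ the quotient $\sin\vartheta/y$ varies along $\sigma$ by a factor of at most $2$.

Let $\varsigma\le1$ be the value of $\sin\vartheta$ at the highest point of $\sigma$. Then $\sin\vartheta/y\le2\varsigma/y_\sigma$, and $\vartheta$ ranges in an interval of length at most $\pi\varsigma$. The $g$-length is therefore
\[
\int y\,dt\le2\int\frac y{\sin\vartheta}\,d\vartheta\le\frac{4y_\sigma}\varsigma\,\pi\varsigma .\qedhere
\]
\end{proof}

\begin{lem}\label{grad}
Almost everywhere in $\{y\le y_0/2\}$,
\[
|\partial_y(b+\log y)|\le\frac{Cy}{d_g(\cdot,a)^2},\qquad|\nabla_xb|_{h}\le\frac C{d_g(\cdot,a)} .
\]
In particular $ye^b$ extends to a positive, locally Lipschitz function on $\overline X\setminus\{a\}$.
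\end{lem}

\begin{proof}
It suffices to prove the bounds for $b_\e$, uniformly for small $\e$. Let $b_\e$ be differentiable at $p$, and let $\delta=\frac12\min\{d_g(p,a),y_0\}$. If $y(p)\ge\delta/4\pi$, the bounds follow from $|db_\e|=1$.

Otherwise, let $\sigma$ be the initial piece of $g$-length $\delta$ of the minimizing geodesic from $p$ to $(\e,a)$. It lies in the collar, and Lemma \ref{geo} gives $y_\sigma\ge\delta/4\pi>y(p)$. Hence at $p$ we have $\vartheta<\frac\pi2$ and $\sin\vartheta\le8\pi y/\delta$. Since $\nabla b_\e=-\dot\sigma$ at $p$,
\[
y|\nabla_xb_\e|_{h_y}=\sin\vartheta,\qquad 0\le y\,\partial_y(b_\e+\log y)=1-\cos\vartheta\le\sin^2\vartheta .\qedhere
\]
\end{proof}

\subsection{Asymptotics near the pole}

Take coordinates $x$ on $M$ centered at $a$, write $z=(y,x)$, and suppose that
\begin{equation}\label{km}
k_z:=h_y(x)-\delta=O(|z|^m),\qquad m\ge1 .
\end{equation}
This can always be arranged with $m=1$. Let $g_0=y^{-2}dz^2$, and let $b_0=\log(|z|^2/y)$ be its Busemann function.

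Denote by $\A^j$ the space of functions $|z|^j\Psi(|z|,z/|z|)$ with $\Psi$ smooth on $[0,r_0)\times\overline{S^n_+}$. A tensor is in $\A^j$ if its components in the frame $y\partial_{z_i}$ are. Thus $g^+-g_0\in\A^m$ and $db_0\in\A^0$. The connections of $g_0$ and $g^+$ preserve each $\A^j$, and they differ by a tensor in $\A^m$. By Taylor's formula, an element of $\A^j$ which is $O(y^i)$ near each boundary point $x\ne0$ is bounded by $Cy^i|z|^{j-i}$.

In the inverted coordinates $(t,\xi)=z/|z|^2$ we have $b_0=-\log t$ and $\nabla^{g_0}b_0=-t\partial_t$. The $g_0$-ray from $z$ to $0$ is the line $\xi=\mathrm{const}$. Put
\[
q=(g^+-g_0)(t\partial_t,t\partial_t)=\frac{4y^2}{|z|^4}\,k_z(x,x),\qquad b_1(t,\xi)=\frac12\int_t^\infty q(t',\xi)\,\frac{dt'}{t'} .
\]
In the original coordinates,
\begin{equation}\label{b1}
b_1(z)=2\int_y^\infty k_{z_\tau}(x,x)\,\frac{\tau\,d\tau}{(\tau^2+|x|^2)^2},\qquad z_\tau=\frac{|z|^2}{\tau^2+|x|^2}\,(\tau,x).
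\end{equation}
Substituting $\tau=y+|z|\tau'$ with $\tau'\ge0$ and differentiating under the integral shows that $b_1\in\A^m$. Its homogeneous part $b_1^{(j)}$ of degree $j$ is obtained by inserting the Taylor term of degree $j$ of $k$ in \eqref{b1}.

The inversion commutes with the reflection $y\mapsto-y$, and $t\partial_tb_1=-q/2$. Hence $\partial_yb_1=0$ on $\{y=0,\ x\ne0\}$. For the same reason, if $h_y$ is even in $y$ modulo $O(y^\ell)$, then so is $b_1$ away from $0$.

\begin{lem}\label{asy}
Let $\tilde b=b_0+b_1$ and $Q=|d\tilde b|^2_{g^+}-1$. Then $Q\in\A^{2m}$ and $b=\tilde b+O(|z|^{2m})$.
\end{lem}

\begin{proof}
Modulo $\A^{2m}$ we have $Q\equiv2\langle db_0,db_1\rangle_{g_0}-q=-2t\partial_tb_1-q=0$. With $\phi=2\log|z|+b_1$ we also have $Q=-2y\partial_y\phi+y^2|d\phi|_g^2$, which is $O(y^2)$ near boundary points $x\neq0$. Hence $|Q|\le Cy^2|z|^{2m-2}$.

Follow the $g_0$-ray from $z$ until, close to $0$, it reaches the height $\e$. At that point $t\e=1+o(1)$, and the $g^+$-distance to $(\e,0)$ is $o(1)$. The $g^+$-length element of the ray is $\sqrt{1+q}\,\frac{dt}t\le(1+\frac q2)\frac{dt}t$. Letting $\e\to0$ gives $b\le\tilde b$.

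For the converse, let $|z|$ be small and let $\sigma$ be a minimizing geodesic from $z$ to $(\e,0)$. For small $\e$, the upper bound shows that its length is at most $\log\frac{|z|^2}{y\e}+2$. A curve with these endpoints which reaches a height $\bar y\le y_0$ has length at least $\log\frac{\bar y^2}{y\e}$. Thus $y_\sigma\le3|z|$, and by Lemma \ref{geo} the $g$-length of $\sigma$ is $O(|z|)$. So $|Q|\le C|z|^{2m-1}y$ along $\sigma$. Since $\tilde b(\e,0)=\log\e$,
\[
\tilde b(z)-\log\e\le\int_\sigma(1+|Q|)\le d_{g^+}\big(z,(\e,0)\big)+C|z|^{2m}.
\]
Letting $\e\to0$ completes the proof.
\end{proof}

\subsection{Rigidity}

The following is the usual splitting argument for Busemann functions.

\begin{lem}\label{rig}
If $Ric_{g^+}\ge-ng^+$ and some $\beta\in C^\infty(X)$ satisfies $|d\beta|=1$ and $\Delta\beta=n$, then $(X,g^+)=\HH^{n+1}$.
\end{lem}

\begin{proof}
Since $\nabla^2\beta(\nabla\beta,\cdot)=0$, Bochner's formula gives
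\[
0=|\nabla^2\beta|^2+Ric(\nabla\beta,\nabla\beta)\ge\tfrac1n(\Delta\beta)^2-n=0 .
\]
Hence $\nabla^2\beta=g^+-d\beta^2$. The flow of $\nabla\beta$ then identifies $(X,g^+)$ with $(\R\times\Sigma,\,d\beta^2+e^{2\beta}g_\Sigma)$, where $\Sigma$ is complete and connected.

As $\beta\to-\infty$, the slices leave every compact set. Their tangent planes have sectional curvature $e^{-2\beta}K_\Sigma-1$ in $X$, and this must tend to $-1$. So $\Sigma$ is flat. A noncontractible loop in $\Sigma$ would give arbitrarily short noncontractible loops near $M$. This is impossible, since such loops lie in coordinate half balls of $\overline X$. Thus $\Sigma=\R^n$.
\end{proof}

\section{Lower bounds for the Green's function}\label{S4}

In this section we prove Theorem \ref{T1}. In both ranges of $\gamma$ we find an explicit function whose image under $P$ is $\delta_a$ minus a nonnegative function.

\subsection{The case $0<\gamma<1$}

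Let $Ric_{g^+}\ge-ng^+$. The Laplacian comparison theorem gives $\Delta d\le n\coth d$ in the sense of distributions, where $d$ is the distance from a point. Hence $\nu=n-\Delta b$ is a nonnegative Radon measure on $X$. Since $|db|=1$, the function $v=e^{-\mu b}$ satisfies
\begin{equation}\label{sub}
\square v=-\mu\,v\,\nu .
\end{equation}

\begin{pro}\label{P1}
Assume (H1), except possibly $P>0$. Then
\[
P\big(\gc\,\varrho(\cdot,a)^{-2\mu}\big)=\delta_a-k_a,\qquad k_a(\xi)=\mu\,\kg\,\gc\int_X\PP(z,\xi)\,v(z)\,d\nu(z).
\]
Here $0\le k_a\in L^1(M)$, and $k_a=0$ only if $(X,g^+)=\HH^{n+1}$.
\end{pro}

\begin{proof}
Let $V=y^{-\mu}v$, so that $V|_M=\varrho(\cdot,a)^{-2\mu}$. By Lemma \ref{asy} with $m=1$ and Lemma \ref{grad},
\begin{equation}\label{Vest}
V=|z|^{-2\mu}(1+O(|z|)),\qquad|\partial_yV|\le Cy|z|^{-2\mu-2}\qquad\text{near }a.
\end{equation}
Away from $a$, the function $V$ is bounded and $\partial_yV=O(y)$.

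Fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$, and set $\chi_\e=\chi(y/\e)$. Let $\varphi\in C^\infty(M)$ and $\Phi=y^{-\mu}\PP\varphi$. Test \eqref{sub} with $\chi_\e\PP\varphi$, test $\square\PP\varphi=0$ with $\chi_\e v$, and subtract. This gives
\begin{equation}\label{test}
-\mu\int_X\chi_\e\,\PP\varphi\;v\,d\nu=\int_X\partial_y\chi_\e\;y^{1-2\gamma}\big(\Phi\,\partial_yV-V\partial_y\Phi\big)\,dV_g .
\end{equation}
By (S1), $-y^{1-2\gamma}\partial_y\Phi\to\kg^{-1}P\varphi$ uniformly. Since $|x|^{-2\mu}$ is integrable, the term containing $\partial_y\Phi$ converges to $\kg^{-1}\int_MVP\varphi$.

In the term containing $\partial_yV$, the region outside the chart contributes $O(\e^{2-2\gamma})$. In the chart we rescale and set $V_\e(z)=\e^{2\mu}V(\e z)$. By \eqref{Vest}, $V_\e\to|z|^{-2\mu}$ locally uniformly on the strip $1\le y\le2$, and $|\partial_yV_\e|\le C(1+|x|)^{-2\mu-2}$ there. This bound is integrable because $\gamma<1$. So $\partial_yV_\e$ converges weakly in $L^1$ of the strip to $\partial_y|z|^{-2\mu}$. For every $y>0$,
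\begin{equation}\label{flux}
\int_{\R^n}y^{1-2\gamma}\partial_y|z|^{-2\mu}\,dx=-2\mu\int_{\R^n}\frac{dx}{(1+|x|^2)^{\mu+1}}=-\frac{2\pi^{n/2}\EG(1-\gamma)}{\EG(\mu)}=-\frac1{\kg\gc}.
\end{equation}
Hence this term converges to $-\varphi(a)/(\kg\gc)$.

Taking $\varphi=1$ in \eqref{test}, monotone convergence gives $\int_X\PP1\;v\,d\nu<\infty$, that is $k_a\in L^1$. For general $\varphi$, dominated convergence then gives
\[
\gc\int_MV\,P\varphi=\varphi(a)-\int_Mk_a\,\varphi .
\]
If $k_a=0$, then $\nu=0$ because $\PP1>0$. In that case $b$ is smooth and Lemma \ref{rig} applies.
\end{proof}

We also need the known fact that $G\ge0$ under (H1), cf.\ \cite[Proposition 1.5]{KMW}. Here is a short proof. If $\varphi\ge0$ and $\varphi(x_0)=0$, then $\PP\varphi\ge0$ and (S1) give $P\varphi(x_0)\le0$. Choose $t>0$ with $P1+t>0$. Applying this observation to $\varphi-\min\varphi$ shows that $(P+t)\varphi<0$ at a negative minimum of any smooth $\varphi$. So $(P+t)^{-1}$ preserves nonnegativity. Since $P>0$, so does $P^{-1}=\sum_{j\ge0}t^j(P+t)^{-j-1}$.

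\subsection{The case $1<\gamma<2$}

Assume (H2), and let $G^1$ be the Green's function of $P^1_h$. Proposition \ref{P1} applies to every order $\gamma'\in(0,1)$. For $\varphi\ge0$ it gives
\[
g_{n,\gamma'}\int_M\varrho(\cdot,a)^{2\gamma'-n}P_h^{\gamma'}\varphi\le\varphi(a).
\]
Let $\gamma'\to1$ using (S2), and take $\varphi=(P_h^1)^{-1}f$ with $f\ge0$ arbitrary. We obtain $G^1\ge g_{n,1}\varrho^{2-n}$. Consequently
\begin{equation}\label{T}
T:=\gc\Big(\frac{G^1}{g_{n,1}}\Big)^{\frac{n-2\gamma}{n-2}}\ \ge\ \gc\,\varrho^{-2\mu}\ \ge\ c>0 .
\end{equation}
Near the diagonal $G^1=g_{n,1}d_h^{2-n}(1+E)$, where $|\partial^I_\xi\partial_w^JE|\le C|w|^{\theta-|J|}$. These estimates pass to $(1+E)^{\frac{n-2\gamma}{n-2}}-1$. So $T-G$ has order $-2\gamma-\theta$. By (S4),
\begin{equation}\label{PT}
PT=I-\mathcal K,
\end{equation}
where $\mathcal K$ has a kernel $k(x,\xi)$ of order $-\theta$. We write $k_a=k(\cdot,a)$.

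\begin{pro}\label{P2}
For every $a\in M$ we have $k_a\ge0$, and $k_a=0$ only if $(X,g^+)=\HH^{n+1}$.
\end{pro}

\begin{proof}
Let $f_j\ge0$ be smooth with $\int_Mf_j=1$ and with supports shrinking to $a$. Put $w_j=g_{n,1}^{-1}(P_h^1)^{-1}f_j$. Then $w_j\ge c>0$ uniformly in $j$. Also $w_j\to G^1(\cdot,a)/g_{n,1}$ in $L^1$, and so
\[
\phi_j:=w_j^{\frac{n-2\gamma}{n-2}}\to T(\cdot,a)/\gc\quad\text{in }L^1(M).
\]
The metric $\hat h=w_j^{4/(n-2)}h=\phi_j^{2/\mu}h$ has scalar curvature $\hat R\ge0$, and $\hat R=0$ outside $\operatorname{supp}f_j$. Let $\hat y$ be its geodesic defining function.

By Lee \cite{Lee} there is $\psi_j>0$ with
\[
\Delta\psi_j=(n+1)\psi_j,\qquad\hat y\psi_j=1+\frac{\hat R}{4n(n-1)}\hat y^2+O(\hat y^\ell),\qquad|d\psi_j|\le\psi_j .
\]
The expansion is that of the Poisson solution with $s=n+1$ in \cite{GZ}, and it may be differentiated. The gradient bound holds because $|d\psi_j|^2-\psi_j^2$ is subharmonic with boundary value $-\hat R/(n(n-1))$. A direct computation gives
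\[
\square\psi_j^{-\mu}=\mu(\mu+1)\,\psi_j^{-\mu}\big(1-|d\log\psi_j|^2\big)\ge0 .
\]

Let $\varphi\ge0$ be smooth and vanish near $a$, and let $j$ be large. Over a neighborhood of $\operatorname{supp}\varphi$ we have $\hat R=0$. There $U=(\hat y\psi_j)^{-\mu}=1+O(\hat y^\ell)$, and $\hat\Lambda1=0$ for the operator $\hat\Lambda$ of $\hat h$. We may therefore apply Lemma \ref{Green} for $\hat h$ to $U$ and $\varphi/\phi_j$. By conformal covariance, and since $\kg<0$, the result reads
\[
-\int_M\phi_j\,P\varphi=|\kg|\,\mu(\mu+1)\int_X\PP\varphi\;\psi_j^{-\mu}\big(1-|d\log\psi_j|^2\big)\ \ge0 .
\]
By \eqref{PT}, the left side converges to $\gc^{-1}\int_Mk_a\varphi$. Hence $k_a\ge0$.

Suppose now that $k_a=0$, and take $\varphi\not\equiv0$, so that $\PP\varphi>0$. Let $\psi_*>0$ solve $\Delta\psi_*=(n+1)\psi_*$ with $y\psi_*\to1$ on $M$. The quotient $\psi_j/\psi_*$ satisfies an elliptic equation without zeroth order term and has boundary values $w_j^{-2/(n-2)}\le C$. Thus $\psi_j\le C\psi_*$. It follows that $1-|d\log\psi_j|^2\to0$ in $L^1_{loc}(X)$.

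Fix $o\in X$. By the gradient bound and elliptic estimates, a subsequence of $\psi_j/\psi_j(o)$ converges in $C^\infty_{loc}$ to some $\psi>0$. The function $\beta=\log\psi$ satisfies $|d\beta|=1$ and $\Delta\beta=n$, and Lemma \ref{rig} applies.
\end{proof}

\begin{lem}\label{KR}
Under (H2) we have $G\ge T$.
\end{lem}

\begin{proof}
The operator $\mathcal K$ is compact on $C^0(M)$ and preserves nonnegativity. Let $r$ be its spectral radius. If $r>0$, the Krein--Rutman theorem gives $0\le f\not\equiv0$ with $\mathcal Kf=rf$. This $f$ is smooth, since $\mathcal K$ has negative order. For $u=Tf>0$, \eqref{PT} yields
\[
0<\int_MuPu=(1-r)\int_Muf .
\]
So $r<1$ in all cases, and $P^{-1}=T\sum_{j\ge0}\mathcal K^j$. Every term of this series has a nonnegative kernel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
For $\HH^{n+1}$ with the round metric at infinity, $\varrho$ is the chordal distance, and $G=\gc\,\varrho^{-2\mu}$ is the classical formula. The two sides transform in the same way under conformal changes.

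In general, set $T=\gc\,\varrho^{-2\mu}$ under (H1), and let $T$ be as in \eqref{T} under (H2). Proposition \ref{P1} and \eqref{PT}, respectively, give
\begin{equation}\label{rep}
G(x,a)-T(x,a)=\int_MG(x,\xi)\,k_a(\xi)\,dV_h(\xi)\qquad\text{for almost every }x .
\end{equation}
In both cases $G\ge0$ and $k_a\ge0$, and the left side is continuous for $x\neq a$. Hence $G\ge T\ge\gc\,\varrho^{-2\mu}\ge c>0$ everywhere off the diagonal. Inserting $G\ge c$ in \eqref{rep} proves the inequality of the theorem with $c_a=c\int_Mk_a$. By Propositions \ref{P1} and \ref{P2}, $c_a>0$ unless $(X,g^+)=\HH^{n+1}$.

It remains to prove \eqref{formula}, so assume (H1). Fatou's lemma in \eqref{rep} gives $A(a)\ge\int_MG(a,\xi)k_a(\xi)$. Suppose that this integral is finite, and average \eqref{rep} over small balls centered at $a$. Since $G$ is comparable to $d_h^{-2\mu}$, the averages of $G(\cdot,\xi)$ are bounded by $CG(a,\xi)$. Dominated convergence gives the reverse inequality. Finally, by Tonelli's theorem, $\int_MG(a,\cdot)k_a$ is the right side of \eqref{formula}.
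\end{proof}

\section{Asymptotics of the Green's functions of PE-manifolds}\label{S5}

In this section $(X,g^+)$ is PE. We show that $e^{-\mu\tilde b}$ solves $\square u=0$ up to an error that is quadratic in $k$. It then replaces the successive corrections used in \cite{MN}.

\subsection{Points where the conformal infinity is flat to finite order}

Let $h=\delta+O(|x|^m)$ with $2m>n-2\gamma$. We may assume $m\le n$. For $0<j<n$, the coefficient of $y^j$ in $h_y$ vanishes if $j$ is odd. If $j$ is even, it is a universal expression in $h$, each term of which contains $j$ derivatives in total \cite{FG}. Hence \eqref{km} holds with the same $m$. We define
\begin{equation}\label{Hj}
H_{j-2\mu}=-\mu\,\gc\,|z|^{-2\mu}\,b_1^{(j)},\qquad m\le j<2m .
\end{equation}
For $j<n$ this function depends only on the $j$-jet of $h$ at $a$.

\begin{lem}\label{quad}
We have $\LL\big(|z|^{-2\mu}e^{-\mu b_1}\big)\in\A^{2m-2\mu}$.
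\end{lem}

\begin{proof}
Let $N=n-\Delta\tilde b$ and $S=\nabla^2\tilde b-g^++d\tilde b\otimes d\tilde b$. Both vanish for the pair $(g_0,b_0)$, so both are in $\A^m$. We have $y^\mu|z|^{-2\mu}e^{-\mu b_1}=e^{-\mu\tilde b}$ and
\[
\square e^{-\mu\tilde b}=-(\mu N+\mu^2Q)\,e^{-\mu\tilde b}.
\]
Since $Q\in\A^{2m}$ by Lemma \ref{asy}, it suffices to show that $N\in\A^{2m}$.

We compute modulo $\A^{2m}$. First,
\[
\operatorname{tr}S=Q-N\equiv-N,\qquad S(\nabla\tilde b,\nabla\tilde b)=\tfrac12\langle d\tilde b,dQ\rangle+Q(1+Q)\equiv0 .
\]
Therefore $|\nabla^2\tilde b|^2\equiv n-2N$. Bochner's formula and the Einstein equation give
\[
0\equiv\tfrac12\Delta Q=|\nabla^2\tilde b|^2-\langle d\tilde b,dN\rangle-n(1+Q)\equiv t\partial_tN-2N .
\]
So a homogeneous part $N_j$ of $N$ with $m\le j<2m$ satisfies $t\partial_tN_j=2N_j$, that is $N_j=t^2c(\xi)$. On the other hand $N_j=O(|z|^j)\to0$ as $t\to\infty$ with $\xi$ fixed. Hence $N_j=0$.
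\end{proof}

Let $\eta=\eta(|z|)$ be a cut-off function supported in the chart and equal to $1$ near $0$. Put
\[
U_1=\eta\,|z|^{-2\mu}e^{-\mu b_1},\qquad
U=\begin{cases}U_1&\text{if }\gamma<1,\\ U_1-\dfrac{\LL U_1}{4(\gamma-1)}&\text{if }\gamma>1,\end{cases}\qquad U_0=U|_M=U_1|_M .
\]
Away from $a$, the function $U_1$ is even in $y$ modulo $O(y^\ell)$. By \eqref{ind} we then have $U=U_0+y^2\Lambda U_0+O(y^\ell)$ and $\LL U=O(y^\ell)$ there. Near $a$ we have $U\in\A^{-2\mu}$, and $\LL U\in\A^{2m-2\mu}$ by Lemma \ref{quad}. Hence
\begin{equation}\label{err}
|\LL U|\le Cy^\ell|z|^{2m-2\mu-\ell}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T2}]
By (S4), $P(\gc U_0)=\delta_a+e$ with $e\in L^1(M)$. Applying Lemma \ref{Green} to test functions which vanish near $a$, we find
\[
e(\xi)=\kg\,\gc\int_X\PP(z,\xi)\,y^\mu\,\LL U\;dV_{g^+}(z).
\]
Since $n-2m<2\gamma$, we can choose $\sigma\in(0,2\gamma)$ with $\sigma\ge n-2m$. By (S3) and \eqref{err}, for $\xi$ in the chart,
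\[
|e(\xi)|\le C\int_{\R^{n+1}_+}y^{\ell-1}\,|z-\xi|^{-n-2\gamma}\,|z|^{2\gamma-\sigma-\ell}\,dz=C'|\xi|^{-\sigma}.
\]
The integral converges at $z=\xi$ because $\ell>2\gamma$, at $0$ because $\sigma<2\gamma$, and at infinity because $\sigma>0$. Its value follows by scaling. Away from $a$ the function $e$ is smooth.

Thus $e\in L^p(M)$ for some $p>\frac n{2\gamma}$. Since $P^{-1}$ has order $-2\gamma$, the Sobolev embedding shows that
\[
G(\cdot,a)-\gc U_0=-P^{-1}e\in C^{0,\alpha}(M).
\]
By Lemma \ref{asy}, $\varrho(x,a)^{-2\mu}=U_0(x)+O(|x|^{2m-2\mu})$, and $m>\mu$. So the lower limit in \eqref{mass} is a finite limit, equal to $-P^{-1}e(a)$. Expanding the exponential,
\[
\gc U_0=\gc|x|^{-2\mu}+\sum_{m\le j<2m}H_{j-2\mu}(x)+O(|x|^{2m-2\mu}).
\]
The terms with $j>2\mu$ are $O(|x|^\alpha)$ after decreasing $\alpha$. The sign and the rigidity follow from Theorem \ref{T1}.
\end{proof}

\subsection{Locally flat conformal infinities}

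\begin{proof}[Proof of Theorem \ref{T3}]
Here $m=n$ and $U=U_1$. The extension operator of \cite{CG} is
\[
D=y^{-1-2\gamma}\LL=-\operatorname{div}_g(y^{1-2\gamma}\nabla_g\,\cdot\,)+y^{1-2\gamma}E_0,
\]
where $E_0$ is smooth on $\overline X$ and equals $-\mu\lambda/y$ near $M$. By Lemma \ref{quad} and \eqref{err}, $DU=y^{1-2\gamma}f$, where $f$ is smooth away from $a$ and lies in $\A^{n-2+2\gamma}$ near $a$. In particular $f\in C^{0,\alpha}(\overline X)$. As in \eqref{flux}, $-\kg\,y^{1-2\gamma}\partial_y(\gc U)\to\delta_a$ as $y\to0$.

Under (H1) the quadratic form of $D$ is coercive on $W^{1,2}(X,y^{1-2\gamma})$, see \cite{GQ,KMW}. Let $W$ be the weak solution of $DW=-\gc\,y^{1-2\gamma}f$ with zero weighted Neumann datum. By uniqueness of the Green's function \cite[Proposition 1.5]{KMW},
\[
\Gamma_a=\gc U+W .
\]
The function $W$ is H\"older continuous by the De Giorgi--Nash--Moser theory for $A_2$ weights \cite{FKS}.

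Now we use \cite[Theorem 1.1]{TTV}. It states in particular that, for $\beta>-1$, a weak solution of $-\operatorname{div}(y^{\beta}B\nabla W)=y^{\beta}F$ with the natural boundary condition is $C^{2,\alpha}$ up to $\{y=0\}$, provided $B\in C^{1,\alpha}$ is symmetric and uniformly elliptic and $F\in C^{0,\alpha}$. With $\beta=1-2\gamma$ and $F=-(\gc f+E_0W)\sqrt{\det g}$, it gives $W\in C^{2,\alpha}$.

Since $b_1^2\in\A^{2n}\subset\A^{n+2}$, near $a$ we have
\[
\gc U-\gc|z|^{-2\mu}-H_{2\gamma}-H_{1+2\gamma}\in\A^{2+2\gamma}.
\]
This remainder is $C^{2,\alpha}$ and vanishes at $0$, which proves the expansion. Restricting to $M$ and comparing with Theorem \ref{T2} gives $w(0)=A(a)$, together with the sign and the rigidity. Formula \eqref{H2g} is \eqref{Hj} for $j=n$, computed by inserting $k_z=y^nh^{(n)}(0)$ in \eqref{b1}.
\end{proof}

\begin{rem}\label{R1}\rm
On $M$, formula \eqref{H2g} reads
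\[
H_{2\gamma}(x)=-\mu\,\gc\,\frac{\EG(\frac n2+1)^2}{\EG(n+2)}\,h^{(n)}_{ij}(0)\,x^ix^j\,|x|^{2\gamma-2}.
\]
If $h^{(n)}(0)\ne0$ and $\gamma\le\frac12$, then $G(x,a)-\gc|x|^{-2\mu}$ is not differentiable at $a$. So the H\"older bound on the tangential gradient in \cite[Conjecture 1.6]{KMW} fails at such points. They occur for the AdS--Schwarzschild metrics with $n\ge3$. These have conformal infinity $S^1\times S^{n-1}$, and their Weyl tensor decays exactly like $y^n$, which forces $h^{(n)}\neq0$.
\end{rem}

\begin{rem}\label{R2}\rm
In \cite[Remark 1.8]{KMW} it is suggested that $A\ge0$ might persist when the Einstein equation holds only to high order at $M$. This is not the case. Let $\gamma<1$ and $g_t^+=e^{2t\chi}g_{\HH^{n+1}}$ with $0\le\chi\in C_c^\infty(\HH^{n+1})$, $\chi\not\equiv0$. The conditions $\lambda_1>s\mu$ and $P>0$ hold for small $t$. Let $\mathcal E_t$ be the bilinear form of $\square$ for $g_t^+$, and let $u_t=y^\mu\Gamma_a$ for this metric. Green's representation of $u_t-u_0$ at $a$ gives $A_t(a)=-\kg(\mathcal E_t-\mathcal E_0)(u_0,u_t)$. Since $|du_0|=\mu u_0$,
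\[
\frac d{dt}\Big|_{t=0}A_t(a)=\kg\,\mu\big((n+1)s-(n-1)\mu\big)\int_{\HH^{n+1}}\chi\,u_0^2>0 .
\]
So the mass is negative for small $t<0$, although $g_t^+$ is hyperbolic near $M$.
\end{rem}

\begin{thebibliography}{99}\small

\bibitem{ALW} S. Almaraz, L. L. de Lima, S. Wang, \emph{A mass-type invariant for smooth metric measure spaces and its relation with the fractional Yamabe problem}, arXiv:2606.23248.

\bibitem{CC} J. S. Case, S.-Y. A. Chang, \emph{On fractional GJMS operators}, Comm. Pure Appl. Math. 69 (2016).

\bibitem{CSS} H. Chan, Y. Sire, L. Sun, \emph{Convergence of the fractional Yamabe flow for a class of initial data}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 21 (2020).

\bibitem{CG} S.-Y. A. Chang, M. d. M. Gonz\'alez, \emph{Fractional Laplacian in conformal geometry}, Adv. Math. 226 (2011).

\bibitem{CY} J. Cheeger, S.-T. Yau, \emph{A lower bound for the heat kernel}, Comm. Pure Appl. Math. 34 (1981).

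\bibitem{Es} J. F. Escobar, \emph{Conformal deformation of a Riemannian metric to a scalar flat metric with constant mean curvature on the boundary}, Ann. of Math. 136 (1992).

\bibitem{FKS} E. Fabes, C. Kenig, R. Serapioni, \emph{The local regularity of solutions of degenerate elliptic equations}, Comm. Partial Differential Equations 7 (1982).

\bibitem{FG} C. Fefferman, C. R. Graham, \emph{The ambient metric}, Ann. of Math. Studies 178, Princeton, 2012.

\bibitem{GLW} L. Gong, M. Li, J. Wei, \emph{A counterexample to a strong maximum principle for the sixth-order GJMS operator}, arXiv:2608.24148.

\bibitem{GQ} M. d. M. Gonz\'alez, J. Qing, \emph{Fractional conformal Laplacians and fractional Yamabe problems}, Anal. PDE 6 (2013).

\bibitem{GGSU} C. R. Graham, C. Guillarmou, P. Stefanov, G. Uhlmann, \emph{X-ray transform and boundary rigidity for asymptotically hyperbolic manifolds}, Ann. Inst. Fourier 69 (2019).

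\bibitem{GZ} C. R. Graham, M. Zworski, \emph{Scattering matrix in conformal geometry}, Invent. Math. 152 (2003).

\bibitem{GuQ} C. Guillarmou, J. Qing, \emph{Spectral characterization of Poincar\'e--Einstein manifolds with infinity of positive Yamabe type}, Int. Math. Res. Not. (2010).

\bibitem{GM} M. Gursky, A. Malchiodi, \emph{Einstein four-manifolds of positive sectional curvature and ADM mass}, arXiv:2609.30803.

\bibitem{Ha} F. Hang, \emph{A remark on the fourth order Q curvature on manifolds with dimension at least 5}, arXiv:2608.30073.

\bibitem{HY} F. Hang, P. C. Yang, \emph{Sign of Green's function of Paneitz operators and the Q curvature}, Int. Math. Res. Not. (2015).

\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators III}, Springer, 1985.

\bibitem{JS} M. Joshi, A. S\'a Barreto, \emph{Inverse scattering on asymptotically hyperbolic manifolds}, Acta Math. 184 (2000).

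\bibitem{KMW} S. Kim, M. Musso, J. Wei, \emph{Existence theorems of the fractional Yamabe problem}, Anal. PDE 11 (2018). Numbering as in arXiv:1603.06617.

\bibitem{Lee} J. M. Lee, \emph{The spectrum of an asymptotically hyperbolic Einstein manifold}, Comm. Anal. Geom. 3 (1995).

\bibitem{Li} M. Li, \emph{On the positivity of Yamabe invariant and Paneitz operator}, arXiv:2608.09279.

\bibitem{MN} M. Mayer, C. B. Ndiaye, \emph{Asymptotics of the Poisson kernel and Green's functions of the fractional conformal Laplacian}, arXiv:2107.11743.

\bibitem{MN2} M. Mayer, C. B. Ndiaye, \emph{Fractional Yamabe problem on locally flat conformal infinities of Poincar\'e--Einstein manifolds}, arXiv:1701.05919.

\bibitem{MM} R. Mazzeo, R. Melrose, \emph{Meromorphic extension of the resolvent on complete spaces with asymptotically constant negative curvature}, J. Funct. Anal. 75 (1987).

\bibitem{Ta} M. E. Taylor, \emph{Partial differential equations II}, Springer, 1996.

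\bibitem{TTV} S. Terracini, G. Tortone, S. Vita, \emph{Higher order boundary Harnack principle via degenerate equations}, Arch. Ration. Mech. Anal. 248 (2024), arXiv:2301.00227.

\bibitem{Wa} F. Wang, \emph{On the positivity of scattering operators for Poincar\'e--Einstein manifolds}, arXiv:1609.06259.

\bibitem{WZ} F. Wang, H. Zhou, \emph{Lower bounds for the relative volume of Poincar\'e--Einstein manifolds}, arXiv:2112.06669.

\bibitem{Zh} H. Zhou, \emph{Comparison theorems for fractional GJMS operators}, arXiv:2607.12859.

\end{thebibliography}
\end{document}
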